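\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Row}{\mathcal R}
\newcommand{\Col}{\mathcal C}

\title{\bf Finiteness of Stationary Configurations of the Planar Five- and Six-vortex Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Five point vortices in the plane have infinitely many relative equilibria if and only if their vorticities are, up to order, proportional to $(2,2,2,2,-1)$. They have finitely many collapse configurations for each prescribed collapse constant that is not purely imaginary. Six vortices of the same sign have finitely many stationary configurations. For every $N\ge5$, the vorticities with infinitely many relative equilibria lie in an explicit algebraic set of codimension two. Upper bounds are also given.

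\medskip
\noindent{\bf 2020 AMS Subject Classification} 76B47, 70F10, 70F15.
\end{abstract}

\section{Introduction}

The planar $N$-vortex problem, which originates with Helmholtz \cite{Helm}, describes $N$ points $z_n\in\mathbb C$ carrying vorticities $\Gamma_n\in\mathbb R\setminus\{0\}$. In suitable units they move according to
\[
\dot z_n=\mathbf iV_n,\qquad V_n=\sum_{j\ne n}\frac{\Gamma_j}{\bar z_n-\bar z_j},\qquad n=1,\dots,N.
\]
A configuration is stationary if its shape does not change. By O'Neil \cite{ON87}, it is then an equilibrium, a rigidly translating configuration, a relative equilibrium or a collapse configuration. We count labeled configurations up to translations, rotations and dilations. Whether their number is finite is the vortex version of Smale's sixth problem \cite{Smale}.

For $J\subset\{1,\dots,N\}$ put
\[
\Gamma_J=\sum_{j\in J}\Gamma_j,\qquad L_J=\sum_{j<k,\ j,k\in J}\Gamma_j\Gamma_k,
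\]
and write $\Gamma$ and $L$ when $J$ is the whole set. A collapse configuration carries a nonreal constant $\Lambda$ of modulus one (Section \ref{sec:prelim}). When counting collapse configurations we prescribe $\Lambda$, since five vortices can collapse along a continuum of shapes \cite{NS}.

For four vortices, generic finiteness is due to O'Neil \cite{ON07} and to Hampton and Moeckel \cite{HM}. Yu removed all conditions on the vorticities.

\begin{theorem}[Yu \cite{Yu}]
Four vortices with nonzero vorticities have finitely many stationary configurations, the constant $\Lambda$ being prescribed in the case of collapse.
\end{theorem}

A sequel \cite{YuII} frees $\Lambda$ for $N=4$. The theorem does not extend as it stands to five vortices, because Roberts \cite{Rob} found a continuum of relative equilibria for the vorticities $(2,2,2,2,-1)$. The best results known to us for $N\ge5$ are the following two.

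\begin{theorem}[Yu--Zhu \cite{YZ}]
Five vortices have at most $6$ equilibria and at most $24$ rigidly translating configurations. They have finitely many relative equilibria if the vorticities lie outside an algebraic set of codimension two, and also if
\begin{equation}\label{H}
\Gamma_JL_J\ne0\quad\text{for every $J$ with }|J|\ge2.
\end{equation}
\end{theorem}

\begin{theorem}[Xue \cite{Xue}]
For any $N$, there are at most $N^{2N}$ relative equilibria unless $\sum_{j<k}c_{jk}\Gamma_j\Gamma_k=0$ for some integers $c_{jk}$, not all zero, with $|c_{jk}|\le2N^{2N}$.
\end{theorem}

Our main result shows that Roberts' vorticities are the only exception for five vortices.

\begin{theorem}\label{Main}
Let $\Gamma_1,\dots,\Gamma_5$ be nonzero real numbers.
\begin{itemize}
\item[i.] There are infinitely many relative equilibria if and only if $(\Gamma_1,\dots,\Gamma_5)$ is proportional to a permutation of $(2,2,2,2,-1)$.
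\item[ii.] For each prescribed $\Lambda\ne\pm\mathbf i$ there are finitely many collapse configurations.
\end{itemize}
\end{theorem}

The same method goes beyond five vortices.

\begin{theorem}\label{Six}
Six vortices satisfying \eqref{H} have finitely many stationary configurations. In particular this holds for any six vorticities of the same sign. The same is true of seven vortices satisfying \eqref{H}, unless for some labeling
\begin{equation}\label{seven}
\Gamma_{1234}\Gamma_7=\Gamma_5\Gamma_6,\qquad L_{1234}=2\Gamma_5\Gamma_6 .
\end{equation}
\end{theorem}

For a partition $\Row$ of $\{1,\dots,N\}$ let $L(\Row)=\sum_{J\in\Row}L_J$. Call the polynomials $L(\Row)+L(\Col)-L$, where $\Row$ and $\Col$ are partitions, \emph{resonance forms}. They are quadratic forms in the vorticities with coefficients in $\{0,1,-1\}$. Let $\mathcal E_N\subset\mathbb C^N$ be the union of the sets $\{Q=\tilde Q=0\}$, where $Q,\tilde Q$ are resonance forms, $Q$ is irreducible, and $\tilde Q$ is not a multiple of $Q$. This is an algebraic set of codimension two.

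\begin{theorem}\label{AllN}
If $N\ge5$ and $(\Gamma_1,\dots,\Gamma_N)\notin\mathcal E_N$, there are finitely many relative equilibria.
\end{theorem}

Like Albouy and Kaloshin \cite{AK} and Yu \cite{Yu}, we complexify the equations and study where a curve of solutions degenerates. Like Xue \cite{Xue}, we work on the compact Riemann surface of that curve, where he obtains one quadratic relation at each point by taking a residue. The new ingredient is an identity between two different solutions. It splits Xue's relation into one relation for each length scale. Each scale is described by a pair of partitions, and for five vortices only three nontrivial pairs need a closer look. No computer calculation is used.

\begin{corollary}\label{Bound}
Each finite set of relative equilibria, or of collapse configurations with prescribed $\Lambda$, in Theorems \ref{Main}--\ref{AllN} has at most $(N!)^2/4$ elements.
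\end{corollary}

We do not settle the case of vorticities of one sign for all $N$; see Section \ref{sec:concl}.

\textbf{Section 2} fixes the notation. \textbf{Section 3} attaches diagrams to a curve of solutions and proves the rules they obey. \textbf{Section 4} lists the diagrams of five vortices, and \textbf{Section 5} analyzes the three problematic ones. The finiteness theorems are proved in \textbf{Section 6} and the upper bound in \textbf{Section 7}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stationary configurations}

A collision-free $z\in\mathbb C^N$ is \emph{stationary} if $V_j-V_k=\Lambda(z_j-z_k)$ for some $\Lambda\in\mathbb C$ and all $j,k$. The value $\Lambda=0$ gives the equilibria, which require $L=0$, and the rigidly translating configurations, which require $\Gamma=0$ \cite{ON87}. If $\Lambda\neq0$, a translation and a dilation bring the equations to the form
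\begin{equation}\label{cc}
V_n=\Lambda z_n,\qquad|\Lambda|=1.
\end{equation}
A solution is a \emph{relative equilibrium} if $\Lambda=\pm1$, and a \emph{collapse configuration} otherwise.

Since $\Gamma_J^2-2L_J=\sum_{j\in J}\Gamma_j^2>0$, every nonempty $J$ satisfies
\begin{equation}\label{real}
\Gamma_J=0\ \Longrightarrow\ L_J<0,\qquad\qquad L_J=0\ \Longrightarrow\ L_{J\cup\{k\}}=\Gamma_J\Gamma_k\ne0\quad(k\notin J).
\end{equation}
Also $L_J\ne0$ when $|J|=2$.

\subsection{Complex central configurations}

Write $v_{jk}=v_k-v_j$ and $\langle u,v\rangle=\sum_j\Gamma_ju_jv_j$, and let $f_n(z)=\sum_{j\ne n}\Gamma_j/(z_n-z_j)$. Grouping the terms in pairs gives, for every $v\in\mathbb C^N$,
\begin{equation}\label{pair}
\langle v,f(z)\rangle=\sum_{j<k}\Gamma_j\Gamma_k\frac{v_{jk}}{z_{jk}} .
\end{equation}
If $z$ solves \eqref{cc}, then $w=\bar\Lambda\bar z$ and $\mu=\Lambda^2$ satisfy
\begin{equation}\label{sys}
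w=f(z),\qquad \mu z=f(w).
\end{equation}
From now on $z$ and $w$ are independent collision-free vectors in $\mathbb C^N$. By \eqref{pair}, a solution satisfies
\begin{equation}\label{moments}
\sum_j\Gamma_jz_j=\sum_j\Gamma_jw_j=0,\qquad\langle z,w\rangle=L=\mu L .
\end{equation}
The maps $(z,w)\mapsto(cz,w/c)$, $c\ne0$, preserve \eqref{sys}. Let $\mathcal A_\mu$ be the set of solutions with $z_{12}=1$. Inequivalent solutions of \eqref{cc} give distinct points of $\mathcal A_\mu$, so it suffices to prove that $\mathcal A_\mu$ is finite. Unless stated otherwise,
\[
\mu=1\qquad\text{or}\qquad\mu\notin\mathbb R .
\]
This covers every $\Lambda$ other than $\pm\mathbf i$.

\subsection{Curves of central configurations}

Suppose that $\mathcal A_\mu$ is infinite. Being locally closed in the Zariski topology, it contains an irreducible algebraic curve. The $z_j$ and $w_j$ are meromorphic functions on the compact Riemann surface $\mathcal X$ of this curve, and no $z_{jk}$ or $w_{jk}$ vanishes identically. Put $r_{jk}^2=z_{jk}w_{jk}$. The following observation is also used in \cite{Xue}.

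\begin{lemma}\label{nonconst}
Some $r_{jk}^2$ is nonconstant on $\mathcal X$.
\end{lemma}

\begin{proof}
Otherwise, for $j\ge3$, the relation $w_{12}=w_{1j}-w_{2j}$ reads $r_{12}^2=r_{1j}^2/z_{1j}-r_{2j}^2/(z_{1j}-1)$. This is a quadratic equation for $z_{1j}$ with constant coefficients and nonzero leading term. So all $z_{jk}$ are constant, and by \eqref{sys} so are $w$ and $z$.
\end{proof}

The surface $\mathcal X$ is fixed throughout Sections 3--5.

\section{Rules of diagrams}

Let $P\in\mathcal X$ have local coordinate $t$, and let $s\in\mathbb Z+\frac12$. For small $t>0$ the pair $(t^{-s}z,\,t^sw)$ solves \eqref{sys}. When discussing a fixed $(P,s)$ we call this pair $(z,w)$ again and take limits as $t\to0^+$. Because $s$ is not an integer, every linear form in $z$, and every linear form in $w$, tends to $0$ or to $\infty$. We write $u\approx v$ if $u/v$ has a finite nonzero limit. The symbol $\ord$ always denotes the order at $P$ before renormalization.

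\begin{definition}
The \emph{diagram} at $(P,s)$ is the pair $(\Row,\Col)$ of partitions of $\{1,\dots,N\}$ in which $j,k$ lie in the same \emph{row} if $z_{jk}\to0$, and in the same \emph{column} if $w_{jk}\to0$. A \emph{cell} is a nonempty intersection of a row and a column. Put $\nu_{jk}=1$ if $j,k$ lie in the same cell, $\nu_{jk}=-1$ if they share neither a row nor a column, and $\nu_{jk}=0$ otherwise. The resonance form of the diagram is
\[
Q=L(\Row)+L(\Col)-L=\sum_{j<k}\nu_{jk}\Gamma_j\Gamma_k .
\]
\end{definition}

As $s$ increases, the rows become finer and the columns coarser. \emph{Transposition} means exchanging rows and columns. Rules I and II below are versions, valid at every scale, of constraints in \cite{Yu}. They hold together with their transposes.

\begin{description}
\item[Rule I] There is $b\in\mathbb C^N$ such that $b_j=b_k$ exactly when $j,k$ lie in the same column, $b_j=0$ exactly when $w_j\to0$, and $\sum_{j\in x}\Gamma_jb_j=0$ for each row $x$. The transposed vector, which describes $z$, is denoted by $a$.

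\item[Rule II] If a row $x$ lies inside a column and $\Gamma_x\ne0$, then $b=0$ on $x$. If $b=0$ on a row $x$, then $L_x=0$.

\item[Rule III] The vorticities satisfy $Q=0$. If $\mu\notin\mathbb R$, then moreover $L=L(\Row)=L(\Col)=0$.

\item[Rule IV] The pairs $(P,s)$ with $\nu\ne0$ form a finite nonempty set, and $\sum_{P,s}\nu_{jk}=0$ for all $j<k$.
\end{description}

\begin{proof}
For a row $x$, formula \eqref{pair} gives
\begin{equation}\label{row}
\sum_{j\in x}\Gamma_jv_jw_j=\sum_{j<k,\ j,k\in x}\Gamma_j\Gamma_k\frac{v_{jk}}{z_{jk}}+\sum_{j\in x,\ k\notin x}\frac{\Gamma_j\Gamma_kv_j}{z_j-z_k}.
\end{equation}
With $v_j=1$ we get $\sum_{j\in x}\Gamma_jw_j\to0$. Expand $w$ in powers of $t$, and let $b$ be a generic linear combination of the coefficient vectors of the negative powers. This proves Rule I, and the first part of Rule II follows. With $v_j=z_j-z_i$, where $i\in x$, we get $\sum_{j\in x}\Gamma_j(z_j-z_i)w_j\to L_x$, which gives the second part.

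For Rule III, let $(z,w)$ and $(\tilde z,\tilde w)$ be any two solutions of \eqref{sys}. Evaluating $\mu\langle\tilde z,w\rangle$ by \eqref{pair} in two ways gives
\begin{equation}\label{twopoint}
\mu\sum_{j<k}\Gamma_j\Gamma_k\frac{\tilde z_{jk}}{z_{jk}}=\sum_{j<k}\Gamma_j\Gamma_k\frac{w_{jk}}{\tilde w_{jk}} .
\end{equation}
Apply this to the points $t$ and $\lambda t$ of $\mathcal X$, without renormalization, and let $t\to0$. With $m_{jk}=\ord z_{jk}$ and $n_{jk}=\ord w_{jk}$ we obtain, for all $\lambda>0$,
\[
\mu\sum_{j<k}\Gamma_j\Gamma_k\lambda^{m_{jk}}=\sum_{j<k}\Gamma_j\Gamma_k\lambda^{-n_{jk}} .
\]
Now $j,k$ share a row if and only if $m_{jk}>s$, and lie in different columns if and only if $-n_{jk}>s$. Adding the coefficients of the powers of $\lambda$ above $s$ gives $\mu L(\Row)=L-L(\Col)$. For $\mu=1$ this says $Q=0$. For $\mu\notin\mathbb R$ it forces $L(\Row)=0$ and $L(\Col)=L$, and $L=0$ by \eqref{moments}.

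Finally, $\nu_{jk}=1$ exactly when $-n_{jk}<s<m_{jk}$, and $\nu_{jk}=-1$ exactly when $m_{jk}<s<-n_{jk}$. Hence $\sum_s\nu_{jk}=\ord r_{jk}^2$. A nonzero meromorphic function on $\mathcal X$ has finitely many zeros and poles, and their orders add up to zero. With Lemma \ref{nonconst} this gives Rule IV.
\end{proof}

Summing Rule III over $s$ recovers the residue relation of \cite{Xue}. We record two consequences of Rules I and II, which also hold transposed.
\begin{itemize}
\item[(a)] The vector $b$ vanishes on every one-element row.
\item[(b)] On a two-element row $\{j,k\}$ both $b_j$ and $b_k$ are nonzero. Moreover $\Gamma_j+\Gamma_k=0$ if and only if $j,k$ share a column.
\end{itemize}
For (b), note that if one of $b_j,b_k$ vanished then both would, giving $\Gamma_j\Gamma_k=0$.

\section{Systematic exclusion of five-vortex diagrams}

In this section and the next, $N=5$. We write $123|45$ for the partition $\{\{1,2,3\},\{4,5\}\}$.

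\subsection{Possible diagrams}

Call a diagram \emph{flat} if it has only one row or only one column. A flat diagram has $\nu\ge0$.

\begin{proposition}\label{list}
In a diagram with only one row, $z\to0$ and every column $y$ has $L_y=0$. Up to relabeling and transposition, a diagram that is not flat is one of the following.
\[
\begin{array}{c|c|c|c|c}
\text{Diagram}&\text{rows}&\text{columns}&\sum_{j<k}\nu_{jk}&\text{constraints}\\\hline
\mathrm I&123|45&124|35&-2&\\
\mathrm{II}&12|34|5&13|24|5&-6&\\
\mathrm{III}&12|3|4|5&1|2|345&-6&\Gamma_{345}=0,\ \Gamma_{12}\ne0\\
\mathrm{IV}&1234|5&12|345&0&\Gamma_{12}=L_{1234}=0
\end{array}
\]
\end{proposition}

\begin{proof}
With one row, $a$ is constant and $L(\Col)=Q=0$. If $a\neq0$, every column has $\Gamma_y=0$, so $L(\Col)<0$ by \eqref{real}. Hence $a=0$, and Rule II gives $L_y=0$.

Now assume that there are at least two columns, and at least as many rows as columns. By (a) there cannot be five rows.

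\emph{Rows $12|3|4|5$.} By (a) and (b), $345$ is a column. If $12$ is a column, then $\Gamma_{12}=0$ and $Q=\Gamma_1\Gamma_2\ne0$. So $1$ and $2$ are separate columns, $\Gamma_{12}\ne0$, and $Q=-\Gamma_{12}\Gamma_{345}$. This is Diagram III.

\emph{Rows $123|4|5$.} Let $J\subset\{1,2,3\}$ be the set where $b\ne0$. It is nonempty, so $|J|\ge2$ by Rule I. Its complement is a column, and
\[
Q=\sum_{y\in\Col,\ y\subset J}L_y-\Gamma_J\Gamma_{45}.
\]
If $J$ is a column, then $\Gamma_J=0$ and $Q=L_J<0$. Otherwise $J$ consists of two columns, one of which has one element. Then $a=0$ on $123$, and by (b) the other column has one element too. The two values of $b$ on $J$ differ, as do $a_4$ and $a_5$, so Rule I gives $\Gamma_J\ne0$ and $\Gamma_{45}\ne0$. Again $Q\neq0$.

\emph{Rows $12|34|5$.} The vector $b$ vanishes only at $5$, so $5$ is a column. Then $a$ vanishes only at $5$, so no other column has one element. If the remaining columns are $1234$ or $12|34$, then $\Gamma_{12}=\Gamma_{34}=0$ and $Q=\Gamma_1\Gamma_2+\Gamma_3\Gamma_4<0$. This leaves Diagram II.

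\emph{Two rows and two columns, one of the four having one element.} After transposing, the rows are $1234|5$. The column $y$ not containing $5$ has $b\ne0$, so $\Gamma_y=0$. With $K=\{1,2,3,4\}\setminus y$ we have $Q=L_y+L_K=L_{1234}$. As $L_y<0$, we need $|K|\ge2$. Since also $|y|\ge2$, this is Diagram IV.

\emph{Rows $123|45$, columns of sizes $3$ and $2$.} If $4,5$ lie in different columns, we have Diagram I. Otherwise $\Gamma_{45}=0$, and the columns are $12|345$ or $123|45$. In the first case $\Gamma_{12}=0$ and $Q=\Gamma_1\Gamma_2+\Gamma_4\Gamma_5<0$. In the second, $Q=0$ gives $L_{123}=\Gamma_4^2>0$. Then $\Gamma_{123}\ne0$, contradicting Rule II.
\end{proof}

In particular,
\begin{equation}\label{no23}
\text{no diagram has two rows and more than two columns, or the reverse.}
\end{equation}

\subsection{Exclusion of Diagram IV}

\begin{proposition}\label{noIV}
Diagram IV does not occur.
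\end{proposition}

\begin{proof}
Let $\delta$ be a difference $z_{jk}$, $j,k\le4$, of lowest order. Apply \eqref{row} to the row $1234$ with $v_j=z_j-z_1$. Since $L_{1234}=0$, we get $\sum_{j\le4}\Gamma_j(z_j-z_1)w_j=o(\delta)$. Here $w_3,w_4\to0$ and $w_2\to\infty$, so $z_{12}=o(\delta)$.

Choose a half-integer strictly between $\ord\delta$ and $\ord z_{12}$. It exceeds $s$. The diagram at this scale has at least three rows and at most two columns, hence one column by \eqref{no23}. One of its rows $x$ satisfies $\{1,2\}\subset x\subsetneq\{1,2,3,4\}$. By Proposition \ref{list}, $L_x=0$. Thus $|x|=3$, and \eqref{real} gives $L_{1234}\ne0$, a contradiction. The transposed diagram is treated in the same way.
\end{proof}

\section{Problematic diagrams}

\subsection{Common features of Diagrams I and II}

Both diagrams contain two rows and two columns that meet in four cells. The $2\times2$ matrix of the total vorticities of these cells has at least three nonzero entries. By Rule I it has a left and a right null vector, each with two distinct entries. So it has rank one, and its entries, row sums, column sums and total sum are all nonzero.

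Multiplying $w$ and all vorticities by one real constant preserves \eqref{sys}. We may therefore assume that the matrix is
\begin{equation}\label{product}
\begin{pmatrix}pq&pq'\\p'q&p'q'\end{pmatrix},\qquad p'=1-p,\quad q'=1-q,\quad\kappa:=pp'qq'\ne0,
\end{equation}
with $p,q$ real, where the first row and the first column contain vortex $1$.

\emph{In the rest of this section $\mu=1$.} The system \eqref{sys} is then symmetric in $z$ and $w$, so transposed diagrams need no separate treatment.

For $j$ in a row $x$ let $\hat z_j=\hat z_x=\Gamma_x^{-1}\sum_{k\in x}\Gamma_kz_k$. Define $\hat w$ likewise from the columns, and put $\zeta=z-\hat z$, $\omega=w-\hat w$. Let $X$ be the value of $\hat z$ on the first row minus its value on the second. Define $Y$ likewise from $\hat w$, and let $\tau=1/(XY)$. Then $X,Y\to\infty$. In Diagram II we have $z_5,w_5\to0$ by (a). So in both diagrams \eqref{moments} shows that, up to $o(1)$,
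\[
z_j=p'X\ \text{ or }-pX\quad\text{on the two rows},\qquad w_j=q'Y\ \text{ or }-qY\quad\text{on the two columns}.
\]
Each vortex $j$ of these rows has $f_j(z)=w_j\approx Y$, so it has a neighbor in its row at $z$-distance $O(1/Y)$. Rows have at most three elements, so $\zeta=O(1/Y)$. Likewise $\omega=O(1/X)$.

\begin{lemma}
Let $I_x=\sum_{j\in x}\Gamma_j\zeta_j^2$ for a row $x$, and $I_y=\sum_{j\in y}\Gamma_j\omega_j^2$ for a column $y$. Then
\begin{equation}\label{star}
\langle\zeta,\omega\rangle-\langle\hat z,\hat w\rangle
=-\sum_{\{x,\tilde x\}}\frac{\Gamma_{\tilde x}I_x+\Gamma_xI_{\tilde x}}{(\hat z_x-\hat z_{\tilde x})^2}
-\sum_{\{y,\tilde y\}}\frac{\Gamma_{\tilde y}I_y+\Gamma_yI_{\tilde y}}{(\hat w_y-\hat w_{\tilde y})^2}+O(\tau^3),
\end{equation}
the sums running over unordered pairs of distinct rows and of distinct columns. In particular the left side is $O(\tau^2)$.
\end{lemma}

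\begin{proof}
The left side equals $\langle\zeta,w\rangle+\langle z,\omega\rangle-\langle z,w\rangle$. By \eqref{pair},
\[
\langle\zeta,w\rangle=L(\Row)+\sum_{\{x,\tilde x\}}\ \sum_{j\in x,\,k\in\tilde x}\Gamma_j\Gamma_k\frac{\zeta_j-\zeta_k}{\hat z_x-\hat z_{\tilde x}+\zeta_j-\zeta_k}.
\]
Expand the fractions, noting that $\hat z_x-\hat z_{\tilde x}\approx X$. The linear terms cancel because $\sum_{j\in x}\Gamma_j\zeta_j=0$, and the quadratic terms give the first sum in \eqref{star}. Treat $\langle z,\omega\rangle$ in the same way. The constant terms add up to $L(\Row)+L(\Col)-L=0$.
\end{proof}

For $i=1,2$, let $D_i$ be the $z$-center of vorticity of the first cell of the $i$-th row minus that of its second cell. Define $E_i$ likewise from $w$ and the $i$-th column. From \eqref{product} and \eqref{moments} we get
\begin{align}
\text{Diagram I:}\quad&\langle\zeta,\omega\rangle=\kappa(D_1-D_2)(E_1-E_2)+\frac{\Gamma_1\Gamma_2}{pq}z_{12}w_{12},&&\langle\hat z,\hat w\rangle=0;\label{covI}\\
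\text{Diagram II:}\quad&\langle\zeta,\omega\rangle=\kappa(D_1-D_2)(E_1-E_2),&&\langle\hat z,\hat w\rangle=\Gamma_5(1+\Gamma_5)z_5w_5.\label{covII}
\end{align}

\subsection{Diagram I}

\begin{proposition}\label{noI}
Diagram I does not occur.
\end{proposition}

\begin{proof}
Put $g=pq=\Gamma_{12}$ and $\delta=\Gamma_2-\Gamma_1$. Rule III gives $\Gamma_1\Gamma_2=2\kappa$, so $\delta^2=g^2-8\kappa$. The limits $\xi_j=\lim Y(z_j-z_3)$, $j=1,2$, are finite. Apply \eqref{row} to the row $123$ with $v_j=z_j-z_3$, and then with $v_j=Y(z_j-z_3)^2$. In the limit,
\[
q'(\Gamma_1\xi_1+\Gamma_2\xi_2)=L_{123}=gq'(2-p),\qquad
q'(\Gamma_1\xi_1^2+\Gamma_2\xi_2^2)=\sum_{j=1}^2\Gamma_j(p-\Gamma_j)\xi_j .
\]
The first equation says that $YD_1\to2-p$. With $D=\xi_1-\xi_2$ it gives $\xi_1=2-p+\Gamma_2D/g$ and $\xi_2=2-p-\Gamma_1D/g$. Substituting in the second equation and dividing by $\Gamma_1\Gamma_2/g$, we get the first of the equations
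\begin{equation}\label{DE}
q'D^2-\delta D=g(2-p),\qquad p'E^2-\delta E=g(2-q).
\end{equation}
The second is its transpose, with $E=\lim X(w_1-w_2)$.

The equation $w_4=f_4(z)$ gives $YD_2\to p'$. So $Y(D_1-D_2)\to1$, and likewise $X(E_1-E_2)\to1$. By \eqref{star} and \eqref{covI}, $\kappa+2\kappa DE/g=0$, that is,
\[
DE=-g/2 .
\]
Dividing the equations \eqref{DE} by $D$ and by $E$ now gives
\[
\delta=q'D+2(2-p)E=p'E+2(2-q)D,
\]
whence $(3-q)D=(3-p)E$. If one of $p,q$ were $3$, both would be, and $\delta^2=81-288$ would be negative. So $D=(3-p)h$ and $E=(3-q)h$ for some $h\ne0$. Put
\[
U=(3-p)(3-q),\qquad W=8p'q'-g,\qquad T=15-7(p+q)+3g .
\]
Then
\[
2h^2U=-g,\qquad\delta=hT,\qquad\delta^2=-gW,\qquad 24T=32U+9W-23g .
\]
The first three relations imply $T^2=2UW$.

Suppose $\delta\ne0$. Then $h$ is real, so $U$, $W$ and $-g$ have the same sign. By the inequality of arithmetic and geometric means,
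\[
24|T|>|32U+9W|\ge24\sqrt{2UW}=24|T|,
\]
which is absurd. Hence $\delta=0$ and $W=T=0$. This gives $g=64/25$ and $p+q=81/25$. After multiplication by $25$ the vorticities are
\[
\Gamma_1=\Gamma_2=32,\qquad\Gamma_5=8,\qquad\Gamma_3+\Gamma_4=-47,\qquad\Gamma_3\Gamma_4=512,
\]
so that $\Gamma_3,\Gamma_4$ are $(-47\pm\sqrt{161})/2$.

For these vorticities $L_J\ne0$ whenever $|J|\ge2$. Indeed, if $J$ contains neither $3$ nor $4$, then $L_J>0$. If it contains exactly one of them, $L_J$ is irrational. If it contains both, $L_J$ is congruent modulo $47$ to $512$, $768$, $1536$ or $2048$, none of which is a multiple of $47$. By Proposition \ref{list}, every flat diagram therefore has $\nu=0$. All other diagrams have $\sum_{j<k}\nu_{jk}<0$, by Propositions \ref{list} and \ref{noIV}. This contradicts Rule IV.
\end{proof}

\subsection{Diagram II}

\begin{proposition}\label{onlyRoberts}
If Diagram II occurs, then $\Gamma_1=\Gamma_2=\Gamma_3=\Gamma_4=-2\Gamma_5$.
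\end{proposition}

\begin{proof}
Here $(\Gamma_1,\dots,\Gamma_4)=(pq,pq',p'q,p'q')$, and Rule III gives $\Gamma_5=-2\kappa$. Subtracting the equations for $w_1$ and $w_2$ gives
\begin{equation}\label{sides}
D_1(w_1-w_2)=\Gamma_{12}-\sum_{l\ge3}\frac{\Gamma_l(z_1-z_2)^2}{(z_1-z_l)(z_2-z_l)}=p+O(\tau^2).
\end{equation}
Likewise $D_2(w_3-w_4)=p'+O(\tau^2)$. Together with the transposed relations and the equations for $z_5$ and $w_5$, this yields
\[
(YD_1,YD_2,XE_1,XE_2)\to(p,p',q,q'),\qquad Yz_5\to-\frac{q-q'}{qq'},\qquad Xw_5\to-\frac{p-p'}{pp'} .
\]
By \eqref{covII}, the terms of order $\tau$ in \eqref{star} give
\[
(p-p')(q-q')(2-3\kappa)=0 .
\]

{\bf Case 1: $\kappa=2/3$.} Since $pp'$ and $qq'$ are at most $1/4$, both are negative. After relabeling, $p,q>1$. Then $\Gamma_2,\Gamma_3<0<\Gamma_4<\Gamma_1$ and $\Gamma_1\Gamma_4=\Gamma_2\Gamma_3=2/3$. So $\Gamma_4<1$ and $\sigma:=-\Gamma_{23}>1$. We have
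\[
\Gamma_5=-\tfrac43,\qquad\Gamma=-\tfrac13,\qquad L=\Gamma_{14}\Gamma_{23}=-\sigma(1+\sigma)<-2.
\]
Since $\nu_{15}=-1$, Rule IV provides a diagram in which $1$ and $5$ share a cell. By Propositions \ref{list}, \ref{noIV} and \ref{noI} it is flat, so $L_J=0$ for some $J\supset\{1,5\}$. But
\[
L_{125}=p^2qq'(2p-1),\qquad L_{135}=q^2pp'(2q-1),\qquad L_{145}=\tfrac23-\tfrac43(1+\sigma)
\]
are nonzero, and so is $L$. If $J$ omits just one index $j\in\{2,3,4\}$, then $L_J=L+\Gamma_j(\Gamma_j+\frac13)$. The last term is less than $\sigma^2$ for $j=2,3$ and less than $\frac43$ for $j=4$, so $L_J<0$. This case is impossible.

{\bf Case 2: $p=1/2$ or $q=1/2$.} By symmetry let $p=1/2$. Put $k=qq'\le1/4$, so that $\kappa=k/4$, $\Gamma_5=-k/2$ and $(q-q')^2=1-4k$. We compare the terms of order $\tau^2$ in \eqref{star}.

By \eqref{sides} and its analogue for $D_2$,
\[
D_1-D_2=-\frac{E_1-E_2}{2(w_1-w_2)(w_3-w_4)}+O(\tau^2/Y),
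\qquad\text{so}\qquad\tau^{-2}\langle\zeta,\omega\rangle\to-\frac{k(1-4k)}8 .
\]
The centers of the rows $12$ and $34$ are $-\Gamma_5z_5\pm X/2$. With $u=(1+\Gamma_5)z_5=O(1/Y)$, it follows that
\[
w_5=\frac12\Big(\frac1{u-X/2}+\frac1{u+X/2}\Big)+O(\tau^2/X)=-\frac{4u}{X^2}+O(\tau^2/X).
\]
Since $\langle\hat z,\hat w\rangle=\Gamma_5uw_5$, we obtain
\[
\tau^{-2}\langle\hat z,\hat w\rangle\to\frac{(2-k)^2(1-4k)}{2k}.
\]
On the right of \eqref{star}, $Y^2I_{12}$ and $Y^2I_{34}$ tend to $k/8$, while $X^2I_{13}\to q^3/4$ and $X^2I_{24}\to q'^3/4$. After division by $\tau^2$, the sums over rows and over columns tend respectively to
\[
\frac k8-\frac{k^2}2\qquad\text{and}\qquad
\frac{q'q^3+qq'^3}4-\frac k8\Big(\frac{q^3}{q'^2}+\frac{q'^3}{q^2}\Big)=\frac{k(1-2k)}4-\frac{1-5k+5k^2}{8k}.
\]
Multiplied by $8k$, the limit of \eqref{star} becomes
\[
(4k-1)\big(k^2+4(2-k)^2\big)=8k^3+2k^2-5k+1=(4k-1)(2k^2+k-1).
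\]
Thus $(4k-1)(3k^2-17k+17)=0$. The second factor is positive for $k\le1/4$. Hence $q=1/2$, and the vorticities are $(\frac14,\frac14,\frac14,\frac14,-\frac18)$.
\end{proof}

\subsection{Diagram III}

\begin{proposition}\label{noIII}
If all the functions $z_jw_j$ are constant on $\mathcal X$, Diagram III does not occur.
\end{proposition}

\begin{proof}
Let $l$ range over $\{3,4,5\}$, and put $G=\Gamma_{12}\ne0$. By Rule I and (a), the quantities $z_1,z_2,w_l$ tend to $0$, while $w_1,w_2,z_l$ tend to $\infty$. Put
\[
m=\Gamma_1w_1+\Gamma_2w_2=-\sum_l\Gamma_lw_l .
\]
We first show that $m\not\equiv0$ and $w_l=O(m)$.

From $\sum\Gamma_l=0$ and $\sum\Gamma_lz_l\to0$ we get $z_{34}\approx z_{35}\approx z_{45}$. Put $X=z_{34}$. Then $z_l=O(X)$. Otherwise a smaller $s$ would give the rows $12|345$ and at least three columns, contrary to \eqref{no23}. Let $\rho$ be a $z_l$ of highest order, that is, a smallest one. The other two are $\approx X$. The identity
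\[
z_3z_4z_5\sum_l\frac{\Gamma_l}{z_l}=\Gamma_3z_{34}z_{35}-z_3\sum_l\Gamma_lz_l,
\]
valid because $\sum\Gamma_l=0$, shows that $\sum\Gamma_l/z_l\approx1/\rho$. Therefore, by \eqref{row} applied to the row $12$,
\[
-m=\sum_l\sum_{j\le2}\frac{\Gamma_l\Gamma_j}{z_l-z_j}=G\sum_l\frac{\Gamma_l}{z_l}+o(\rho^{-2})\approx\frac1\rho .
\]
Since $w_l=f_l(z)=O(1/\rho)$, the claim follows.

Now put $Y=w_1-w_2$, so that $Gw_1=\Gamma_2Y+m$. The equation $z_1=f_1(w)$ gives
\[
z_1w_1=\frac{\Gamma_2w_1}Y+\sum_l\frac{\Gamma_l}{1-w_l/w_1}
=\frac{\Gamma_2^2}G+\frac mY\Big(\frac{\Gamma_2}G-\frac G{\Gamma_2}+o(1)\Big).
\]
The function $m/Y$ is nonzero and tends to zero, and $z_1w_1$ is constant. Hence $\Gamma_2=\pm G$. In the same way $\Gamma_1=\pm G$. This is incompatible with $\Gamma_1+\Gamma_2=G\ne0$.
\end{proof}

\section{Finiteness results}

In each of the following three subsections we suppose that $\mathcal A_\mu$ is infinite and take $\mathcal X$ as in Section \ref{sec:prelim}. The finiteness statements therefore hold for complex solutions as well.

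\subsection{Five vortices}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\mu=1$, and assume that the vorticities are not proportional to a permutation of $(2,2,2,2,-1)$. By Propositions \ref{list}, \ref{noIV}, \ref{noI} and \ref{onlyRoberts}, every diagram is flat or, up to relabeling and transposition, Diagram III. In these diagrams each vortex has $z_j\to0$ or $w_j\to0$.

If $z_jw_j$ had a pole at $P$, then at $s=\ord z_j+\frac12$ both $z_j$ and $w_j$ would tend to infinity. So all $z_jw_j$ are holomorphic on $\mathcal X$, hence constant. By Proposition \ref{noIII} every diagram is flat. Then $\nu\ge0$ always, contradicting Rule IV.

Conversely, take the vorticities $(2,2,2,2,-1)$ and Roberts' rhombi $z=(\alpha,\mathbf i\beta,-\alpha,-\mathbf i\beta,0)$, with $\alpha,\beta>0$. Direct substitution gives $V_n=4z_n/(\alpha^2+\beta^2)$. This proves (i).

Let $\mu\notin\mathbb R$, so that $L=L(\Row)=L(\Col)=0$ in every diagram. In the notation \eqref{product}, the value of $L(\Row)$ in Diagrams I, II and III is respectively
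\[
L-pp',\qquad(p^2+p'^2)qq',\qquad\Gamma_1\Gamma_2 ,
\]
and none of these vanishes. So neither these diagrams nor their transposes occur. Diagram IV is excluded by Proposition \ref{noIV}. Again every diagram is flat, contradicting Rule IV. This proves (ii).
\end{proof}

\begin{remark}\label{imag}
For $\Lambda=\pm\mathbf i$ the complex statement is false. Take the vorticities $(2,2,2,2,-3)$ and $z=(\alpha,\beta,-\alpha,-\beta,0)$. Then
\[
w=f(z)=\frac{2(\alpha^2+\beta^2)}{\alpha^2-\beta^2}\Big(\frac1\alpha,-\frac1\beta,-\frac1\alpha,\frac1\beta,0\Big)
\]
satisfies $f(w)=-z$ for generic $\alpha,\beta\in\mathbb C$. So $\mathcal A_{-1}$ is infinite.
\end{remark}

\subsection{Six and seven vortices}

\begin{proof}[Proof of Theorem \ref{Six}]
Since $\Gamma L\ne0$, every stationary configuration is a relative equilibrium, so $\mu=1$. By \eqref{H} and Rule II, a row contained in a column has one element, and likewise with rows and columns exchanged.

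By Rule IV, some diagram has $\nu\ne0$ and $\sum_{j<k}\nu_{jk}\ge0$. Let $K$ be one of its largest cells, and let $x$ and $y$ be the row and column containing $K$. Then $n=|K|\ge2$. Put
\[
r=|x\setminus K|\ge1,\qquad c=|y\setminus K|\ge1,\qquad d=N-n-r-c .
\]
At least $nd+rc$ pairs have $\nu_{jk}=-1$. We compare this with the number of pairs having $\nu_{jk}=1$, which we call positive.

Suppose $d=0$. All rows other than $x$ lie in $y$, so they have one element and $b=0$ on $y$. Rule I for $x$ then gives $r\ge2$. Likewise $c\ge2$, so $n\le3$. The only positive pairs are those in $K$. There are at most $3$ of them, and $3<rc$. Hence $d\ge1$.

If $n=2$, there are at most $3$ positive pairs, while $2d+rc\ge N-2\ge4$. If $n=3$ and $N=6$, there are $3$ positive pairs, while $3d+rc=4$. If $n=3$ and $N=7$, there are at most $4$, while $3d+rc\ge5$. The only remaining case is $N=7$, $n=4$, $r=c=d=1$. This proves the assertion for six vortices.

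In the remaining case label the vortices so that $K=1234$, $x=12345$ and $y=12346$. If $5$ were a column, then $a=0$ on $x$, and Rule I for $y$ would give $a_6=0$, although $6\notin x$. So $57$ is a column, and likewise $67$ is a row. Rule I now gives $\Gamma_{1234}\Gamma_7=\Gamma_5\Gamma_6$, and Rule III gives $L_{1234}=\Gamma_{1234}\Gamma_7+\Gamma_5\Gamma_6$. These are the relations \eqref{seven}.
\end{proof}

\subsection{Any number of vortices}

\begin{proof}[Proof of Theorem \ref{AllN}]
We show that the vorticities lie in $\mathcal E_N$. In any diagram,
\begin{equation}\label{twin}
\nu_{jk}=1\ \Longrightarrow\ \nu_{jl}=\nu_{kl}\quad\text{for all }l\ne j,k.
\end{equation}
By Rule IV some diagram has a pair with $\nu_{jk}=1$. We claim that its form $Q$ is irreducible. Otherwise $Q$ is a product of two linear forms. As $Q$ contains no squares, they involve disjoint sets of variables, say with indices in $S\ni j$ and $\tilde S\ni k$. An index $l\in S\setminus\{j\}$ would have $\nu_{jl}=0\ne\nu_{kl}$, contrary to \eqref{twin}. So $S=\{j\}$, and likewise $\tilde S=\{k\}$. Then $Q=\Gamma_j\Gamma_k$, which contradicts Rule III.

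It remains to find a diagram whose form is not a multiple of $Q$. If there is none, every nonzero coefficient vector equals $\nu$ or $-\nu$, and by Rule IV both occur. Fix a diagram for each sign. Let $K$ be a cell with at least two elements in either one, and call the other diagram the opposite one. We claim that
\begin{equation}\label{isol}
\nu_{jl}=0\ \text{ for all }j\in K,\ l\notin K,\qquad\text{and}\qquad|K|=2 .
\end{equation}
If $j\in K$ and $l\notin K$ shared neither a row nor a column, then in the opposite diagram $l$ would share a cell with every element of $K$. But there the elements of $K$ lie in distinct rows and distinct columns. This proves the first part.

So in the opposite diagram each $l\notin K$ shares a row or a column with every element of $K$. If $|K|\ge3$, no such $l$ can exist. The opposite diagram then has $N$ rows and $N$ columns, contrary to (a). This proves \eqref{isol}, for the cells of both diagrams.

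Now take such a cell $K=\{j,k\}$. In the opposite diagram the other $N-2\ge3$ vortices lie in two cells: the row of $j$ intersected with the column of $k$, and the row of $k$ intersected with the column of $j$. Each has at most two elements, so both are nonempty and one has exactly two. These two cells share neither a row nor a column, which contradicts \eqref{isol}.
\end{proof}

\section{Upper bounds}

We extend to all $N$ the B\'ezout count made for $N=4$ in \cite[Section 7.2]{Yu}, which rests on O'Neil's polynomial form of the equations \cite{ON07}.

\begin{proof}[Proof of Corollary \ref{Bound}]
By \eqref{pair} and the Vandermonde determinant, for collision-free $z$ the equation $w=f(z)$ is equivalent to
\[
\sum_j\Gamma_jz_j^mw_j=\sum_{j<k}\Gamma_j\Gamma_k\frac{z_k^m-z_j^m}{z_k-z_j},\qquad m=0,\dots,N-1 .
\]
These are polynomial equations of degrees $1,\dots,N$. The same holds for $\mu z=f(w)$. If there is any solution, then $\mu L=L$, so the two equations of degree $2$ are equivalent. Replace one of them by $z_{12}=w_{12}$. Each point of $\mathcal A_\mu$ then corresponds to exactly two collision-free solutions.

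When $\mathcal A_\mu$ is finite, these solutions are isolated. By B\'ezout's theorem \cite{Ful}, the number of isolated solutions is at most the product of the degrees, which is $(N!)^2/2$.
\end{proof}

\section{Conclusion}\label{sec:concl}

The two-point identity \eqref{twopoint} imposes a resonance at every scale of a degenerating curve of solutions. This settles the finiteness problem for relative equilibria of five vortices with arbitrary vorticities, and of six vortices of one sign. For every $N\ge5$ it confines the exceptions to codimension two.

Two questions are left open. The first concerns real collapse configurations of five vortices with $\Lambda=\pm\mathbf i$ and arbitrary vorticities. Remark \ref{imag} shows that finiteness cannot always be proved there in the complex domain.

The second, and the main one, is finiteness for all vorticities of one sign when $N\ge7$. Rules I--IV alone cannot prove it for all $N$. For eight identical vortices, the diagram whose four cells have sizes $\left(\begin{smallmatrix}3&3\\1&1\end{smallmatrix}\right)$ satisfies Rules I--III, and its relabelings together satisfy Rule IV.

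\begin{thebibliography}{99}

\bibitem{AK} A.~Albouy and V.~Kaloshin. Finiteness of central configurations of five bodies in the plane. {\em Annals of Mathematics}, 176:535--588, 2012.

\bibitem{Ful} W.~Fulton. {\em Intersection Theory}. Second edition, Springer, 1998.

\bibitem{HM} M.~Hampton and R.~Moeckel. Finiteness of stationary configurations of the four-vortex problem. {\em Transactions of the American Mathematical Society}, 361:1317--1332, 2009.

\bibitem{Helm} H.~Helmholtz. \"Uber Integrale der hydrodynamischen Gleichungen, welche den Wirbelbewegungen entsprechen. {\em Journal f\"ur die reine und angewandte Mathematik}, 55:25--55, 1858.

\bibitem{NS} E.~A. Novikov and Yu.~B. Sedov. Vortex collapse. {\em Zhurnal Eksperimentalnoi i Teoreticheskoi Fiziki}, 77:588--597, 1979.

\bibitem{ON87} K.~A. O'Neil. Stationary configurations of point vortices. {\em Transactions of the American Mathematical Society}, 302:383--425, 1987.

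\bibitem{ON07} K.~A. O'Neil. Relative equilibrium and collapse configurations of four point vortices. {\em Regular and Chaotic Dynamics}, 12:117--126, 2007.

\bibitem{Rob} G.~E. Roberts. A continuum of relative equilibria in the five-body problem. {\em Physica D}, 127:141--145, 1999.

\bibitem{Smale} S.~Smale. Mathematical problems for the next century. {\em The Mathematical Intelligencer}, 20(2):7--15, 1998.

\bibitem{Xue} J.~Xue. Generic finiteness of rotating relative equilibria in the planar $N$-vortex problem. arXiv:2611.19478, 2026.

\bibitem{Yu} X.~Yu. Finiteness of stationary configurations of the planar four-vortex problem. {\em Advances in Mathematics}, 435:109378, 2023. Section numbers refer to arXiv:2103.06037.

\bibitem{YuII} X.~Yu. Finiteness of stationary configurations of the planar four-vortex problem. II. arXiv:2111.07292, 2021.

\bibitem{YZ} X.~Yu and S.~Zhu. On finiteness of stationary configurations of the planar five-vortex problem. {\em Mathematische Annalen}, 392:4023--4069, 2025.

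\end{thebibliography}

\end{document}
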